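\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\up}{\mathrm{up}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The generalized Riemann problem in three-dimensional MHD]
{The Generalized Riemann Problem in Three-Dimensional Magnetohydrodynamics:
Shocks, Rarefaction Waves, and Current-Vortex Sheets without Compatibility
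Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shocks, rarefaction waves, and current-vortex sheets each have a
multidimensional existence theory. Each theory imposes compatibility
conditions on the initial data, whose role is to suppress the other waves.
We solve the problem in which all three are produced together, for ideal
compressible magnetohydrodynamics (MHD) in three space dimensions. The data
are smooth on the two sides of a curved surface to which the magnetic field is
tangent. They satisfy no jump condition and no compatibility condition, and
the jump may be large. We assume that the planar Riemann problems at the points
of the surface have a stable middle wave, and that each of the two fast waves
is either a uniformly stable shock everywhere or a rarefaction wave everywhere.
The strength of a rarefaction wave may vanish on an arbitrary set. We prove
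that there is a piecewise smooth entropy solution with this wave pattern,
locally in time, and that it is unique in its class. In particular, the
existence theorems of Chen--Wang and Trakhinin for current-vortex sheets extend
to smooth data that satisfy only the Rankine--Hugoniot conditions and the
stability condition; the sheet then emits two weak discontinuities.
\end{abstract}
\maketitle

\section{Introduction}

This paper studies how an initial discontinuity across a curved surface is
resolved by the equations of ideal compressible magnetohydrodynamics (MHD):
\begin{equation}\label{mhd}
\begin{cases}
\p_t\rho+\nabla\cdot(\rho v)=0,\\
\p_t(\rho v)+\nabla\cdot(\rho v\otimes v-H\otimes H)+\nabla q=0,\\
\p_tH-\nabla\times(v\times H)=0,\qquad \nabla\cdot H=0,\\
\p_t(\rho E)+\nabla\cdot\big((\rho E+q)v-(v\cdot H)H\big)=0.
\end{cases}
\end{equation}
The unknowns are the density $\rho>0$, the velocity $v$, the magnetic field
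$H$, and the entropy $S$. The internal energy $e(\rho,S)$ is smooth, and
\[
p=\rho^2e_\rho,\qquad q=p+\tfrac12|H|^2,\qquad
E=e+\tfrac12|v|^2+\tfrac{|H|^2}{2\rho}.
\]
We write $c^2=p_\rho$, $c_A^2=|H|^2/\rho$, $c_f^2=c^2+c_A^2$, and
$G=p_S/(\rho e_S)$ for the Gr\"uneisen coefficient. We assume that
$e_S>0$, $c>0$, $G\ge0$, and $\p_\rho(\rho c)>0$, as for every polytropic gas.

Put $B=H/\rho$ and $D=\p_t+v\cdot\nabla$. Where $U=(\rho,v,B,S)$ is smooth and
$\nabla\cdot H=0$, system \eqref{mhd} becomes
\begin{equation}\label{sys}
D\rho+\rho\nabla\cdot v=0,\qquad
\rho Dv+\nabla q-H\cdot\nabla H=0,\qquad
DB=B\cdot\nabla v,\qquad DS=0.
\end{equation}
We abbreviate this as $\p_tU+\sum_j\cA_j(U)\p_jU=0$. It is symmetrized by the
following quadratic form in a variation $V=\dot U$:
\begin{equation}\label{energy}
\cE(V)=\frac{\dot p^2}{\rho c^2}+\rho|\dot v|^2+|\dot H|^2+\dot S^2 .
\end{equation}

In one space dimension, a jump in piecewise smooth data splits into shocks,
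rarefaction waves, and contact discontinuities, arranged as in the Riemann
problem for the two limiting states; see Li--Yu \cite{LY}. In several
dimensions these waves were first constructed one at a time: shocks by Majda
\cite{Ma}, rarefaction waves by Alinhac \cite{Al}, weak discontinuities by
M\'etivier \cite{Me91}, and two-dimensional supersonic vortex sheets by
Coulombel--Secchi \cite{CS}. For three-dimensional MHD, Trakhinin \cite{Tr05}
found a stability condition for current-vortex sheets. Chen--Wang \cite{CW} and
Trakhinin \cite{Tr09} then proved nonlinear existence; see Zhang \cite{Zh} for
later developments. All these theorems require compatibility conditions of high
order on the initial surface. They therefore concern sets of data of infinite
codimension.

Several waves issuing from one surface were constructed by Harabetian \cite{Ha}
for analytic data, where multidimensional stability plays no role. Outside the
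analytic class, M\'etivier \cite{Me86} treated two shocks, and Li \cite{Li} a
shock together with a rarefaction wave. For two-dimensional gas dynamics we
refer to Chen--Li \cite{CL}, Luo--Yu \cite{LuY}, and Jia--Luo \cite{JL}. In
three-dimensional gas dynamics the middle wave of a Riemann solution is in
general a vortex sheet, which is unstable in the sense of Hadamard. No general
existence theorem for smooth data can be expected there.

When the magnetic field is tangent to the initial surface, the Riemann problem
of MHD has the same three-wave pattern as in gas dynamics, but its middle wave
can be stable. The purpose of this paper is to show that the three
multidimensional theories then fit together, and that the generalized Riemann
problem can be solved with no compatibility conditions (Theorem \ref{main}). We
know of no earlier construction, in three dimensions and outside the analytic
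class, of a shock, a vortex sheet, and a rarefaction wave issuing from one
curved surface.

The main difficulty lies between the sheet and a shock. The width of this
region shrinks to zero as $t\to0$, so a sound wave is reflected infinitely many
times in it. The sheet does not satisfy the uniform Lopatinskii condition, and a
loss of regularity at each reflection would accumulate. We use the secondary
symmetrizer of \cite{Tr05} and the decoupled boundary problem of \cite{CW}. As
in \cite{Tr05,Tr09}, the gradient of the front is recovered from the normal
components of the velocity and of the two magnetic fields. We show that the
resulting gain of half a derivative is exactly what is needed to treat all terms
that contain the front as a small perturbation, in spaces with the weight
$t^{-\gamma}$. This argument requires every basic state of the iteration to
satisfy the magnetic constraints exactly. We arrange this by taking the particle
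labels as unknowns; they are continuous across shocks.

The rarefaction waves are handled differently. A fast wave is the extreme wave
of the system, so a fan is not influenced by the flow behind it. We construct it
first, from the data on one side, by solving a singular Cauchy problem. Its
trailing edge is then a known surface, and we remove this characteristic
boundary by a device of Rendall \cite{Re}. No lower bound for the strength of the
fan is needed. The general plan of correcting a formal solution in spaces
weighted by powers of $t$ goes back to \cite{Me86,Al}.

The paper is arranged as follows. Section 2 formulates the problem and states
the main theorem. Sections 3--4 treat the linearized problem in the wedge around
the sheet. Section 5 constructs the rarefaction waves and the approximate
solutions. Section 6 contains the iteration, and Section 7 completes the proof of
existence and uniqueness. Section 8 proves the facts about fast shocks that are
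used earlier.

\section{Riemann Configurations and Main Theorem}

In this section we describe the elementary waves, formulate the free boundary
problem, and state the results. We write $x=(x_1,y)\in\R\times\T^2$. For a front
$x_1=\sigma(t,y)$ we put $N=(1,-\nabla_y\sigma)$, $v_N=v\cdot N$, and
$H_N=H\cdot N$.

Suppose that fluid crosses the front from a state $U^\up$ to a state $U$. Put
$[f]=f-f^\up$ and $j=\rho^\up(v_N^\up-\sigma_t)\ne0$. The Rankine--Hugoniot
conditions consist of four kinematic and four dynamic relations:
\begin{gather}
\rho(v_N-\sigma_t)=j,\qquad j[B]=H_N^\up[v],\label{kin}\\
j[v]+[q]N=H_N^\up[H],\qquad j[E]+[qv_N]=H_N^\up[v\cdot H].\label{dyn}
\end{gather}
Relations \eqref{kin} imply $[H_N]=0$. They determine $(\rho,B)$ from $v$,
$\sigma$, and $U^\up$.

A \emph{current-vortex sheet} is a front $x_1=\psi(t,y)$ on which
\begin{equation}\label{sheet}
\psi_t=v_N^+=v_N^-,\qquad [q]=0,\qquad H_N^\pm=0,
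\end{equation}
where now $[f]=f^+-f^-$. We call it \emph{stable} if it satisfies the condition
of \cite{Tr05,CW,Tr09}:
\begin{equation}\label{stab}
H^+\times H^-\ne0,\qquad
[v]=\lambda^+H^+-\lambda^-H^-\quad\text{with}\quad
(\lambda^\pm)^2<\frac{(c^\pm)^2}{\rho^\pm(c^\pm)^2+|H^\pm|^2}.
\end{equation}

Next consider a planar, entropy increasing, fast Lax shock with $H_N=0$ and
compression ratio $r=\rho/\rho^\up>1$. Choose the frame and the units so that the
shock is at rest at $x_1=0$ and the state behind it, in $x_1>0$, has
\begin{equation}\label{frame}
\rho=c_f=1,\qquad v=Me_1,\qquad H=c_Ae_2,\qquad 0<M<1 .
\end{equation}
A magnetosonic wave with wave vector $k$ has, relative to the fluid, a frequency
$\Omega$ satisfying
\begin{equation}\label{disp}
\Omega^4=(k_1^2+k_2^2+k_3^2)(\Omega^2-c_A^2c^2k_2^2).
\end{equation}
Set
\begin{equation}\label{Delta}
\Delta=\frac{1-M^2}{(r-1)M^2}-G\,\frac{\Omega+Mk_1}{\Omega}
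-\frac{c^2(k_2^2+k_3^2)}{\Omega^2}-\frac{c_A^2c^2k_2^2}{rM^2\Omega^2}
-\frac{c_A^2k_3^2}{\Omega^2-c_A^2k_2^2}.
\end{equation}
We call the shock \emph{stable} if $M^2\ge\frac16$ and $\Delta>0$ at every real
simple root $\Omega(k)\neq0$ of \eqref{disp} with $\p_{k_1}\Omega\le-M$. These
roots are the waves that can reach the shock from behind. For $c_A=0$ the
condition on $\Delta$ is Majda's inequality $(G+1)(r-1)M^2<1$.

\begin{lemma}\label{shock}
Let $c_A>0$.

{\rm(i)} A stable shock satisfies the uniform Lopatinskii condition. Every real
characteristic root of \eqref{sys} behind it is either simple or totally
nonglancing; the latter means that the symmetrized boundary matrix is definite
on the kernel of the symbol.

{\rm(ii)} If the speed of a stable shock is varied, with its normal and $U^\up$
fixed, then $\dot q\,\dot v_n>0$. Here $v_n$ is the velocity component in the
direction in which the shock advances into the fluid.

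{\rm(iii)} Put $z_0=2M^{1/3}-M^{-1/3}$. The shock is stable if $M^2\ge\frac16$ and
\begin{equation}\label{suff}
\frac{1-M^2}{(r-1)M^2}>G(1-Mz_0)+1-z_0^2+\frac{1-M^{2/3}}{rM^2}.
\end{equation}
In particular, all sufficiently weak shocks are stable.
\end{lemma}

The proof is given in Section 8. For earlier normal mode analyses of MHD shocks,
see \cite{GK,Tr03,MZ}.

Let $\psi_0\in C^\infty(\T^2)$, $\Gamma_0=\{x_1=\psi_0(y)\}$, and
$N_0=(1,-\nabla\psi_0)$. Let $U_0^\pm$ be smooth on
$\{\pm(x_1-\psi_0)\ge0\}$ and constant for large $|x_1|$, with
\begin{equation}\label{data}
\nabla\cdot H_0^\pm=0,\qquad H_0^\pm\cdot N_0=0\quad\text{on }\Gamma_0 .
\end{equation}
For each $y$, the two traces of $U_0^\pm$ define a planar Riemann problem in the
direction $N_0(y)$. Its characteristic speeds are $v_n\pm c_f$ and, six times,
$v_n$. The vector $B$ and the tangential velocity do not change across the two
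fast waves. The problem is thus that of gas dynamics with the convex pressure
laws $q=p(\rho,S)+\frac12\rho^2|B_0^\pm|^2$. Its two middle states $U_*^\pm(y)$
have a common total pressure $q_*(y)$ and are separated by a current-vortex
sheet. Our hypotheses involve only these planar problems.

\medskip
\noindent{\bf(H1)} The planar problems have solutions without vacuum, whose
middle states $U_*^\pm(y)$ are smooth in $y$.

\noindent{\bf(H2)} The states $U_*^\pm(y)$ satisfy \eqref{stab} for every $y$.

\noindent{\bf(H3)} Each of the two sides is either a \emph{shock side}, on which
$q_*>q_0^\pm$ and the shock is stable for every $y$, or an \emph{expansion side},
on which $q_*\le q_0^\pm$ for every $y$.

\medskip
Let $\mu(U,N)$ be the largest eigenvalue of $\cA(U,N)=\sum N_j\cA_j(U)$. Near
$H_N=0$ it is simple and genuinely nonlinear. We describe the $+$ side; the $-$
side is always obtained by reflection. A surface $x_1=\chi(t,y)$ is a \emph{fast
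characteristic} if $\chi_t=\mu(U,N)$ on it. On an expansion side, let
$U_{(0)}(\zeta,y)$ be the planar rarefaction profile through $U_0^+$,
parametrized by
\begin{equation}\label{profile}
\mu(U_{(0)}(\zeta,y),N_0)=\mu(U_0^+,N_0)+\zeta .
\end{equation}
It reaches $U_*^+$ at some $\zeta=\zeta_*(y)\le0$. A \emph{centered wave} with
leading edge $\chi$ is a solution of \eqref{sys} which is smooth in the variables
$(t,\zeta,y)$, $\zeta=(x_1-\chi)/t$, on a set
$\{0\le t\le T,\ \zeta_*-\epsilon\le\zeta\le0\}$ with $\epsilon>0$, and which equals
$U_{(0)}$ at $t=0$.

\medskip
\noindent{\bf Free Boundary Problem.} {\it Find smooth functions
$\chi^-\le\phi^-\le\psi\le\phi^+\le\chi^+$ on $[0,T]\times\T^2$, all equal to
$\psi_0$ at $t=0$, and a bounded entropy solution $U$ of \eqref{mhd} with data
$U_0^\pm$, such that:
\begin{itemize}
\item $U$ is smooth in $(t,x)$, up to the boundary, in each of the four regions
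$x_1\le\chi^-$, $\phi^-\le x_1\le\psi$, $\psi\le x_1\le\phi^+$, and $x_1\ge\chi^+$;
\item $x_1=\psi$ is a current-vortex sheet, whose states at $t=0$ are $U_*^\pm$;
\item on a shock side, $\phi^\pm=\chi^\pm$ is a fast shock;
\item on an expansion side, $\phi^\pm$ and $\chi^\pm$ are fast characteristics,
$U$ is continuous across them, and between them $U$ is the restriction of a
centered wave with leading edge $\chi^\pm$.
\end{itemize}}

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{data} and {\rm(H1)--(H3)}. Then the free boundary problem has a
solution for some $T>0$. Any two solutions coincide for small $t$.
\end{theorem}

The theorem covers all four combinations of shocks and rarefaction waves. No
relation between the derivatives of $U_0^+$ and $U_0^-$ is required. Condition
\eqref{stab} is imposed on the middle states and not on the data. For example,
for two plasmas at rest, separated by a curved diaphragm, (H2) only says that the
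two magnetic fields are nowhere parallel on it. For current-vortex sheets
themselves we obtain two consequences.

\begin{corollary}\label{c1}
Suppose that the data satisfy \eqref{data}, and that $[v_N]=[q]=0$ and
\eqref{stab} hold on $\Gamma_0$. Then there is a local solution which consists of
a smooth current-vortex sheet and two fast characteristic surfaces. It is
continuous across these two surfaces and smooth in the four regions bounded by
the three fronts.
\end{corollary}

\begin{corollary}\label{c2}
Let $\bar U^\pm$ be a stable planar current-vortex sheet on $x_1=0$. Let the data
satisfy \eqref{data}, and let $|\nabla\psi_0|+|U_0^\pm-\bar U^\pm|$ be
sufficiently small on $\Gamma_0$. Let $\mathcal N$ be the union of the boundaries
of the two open sets $\{q_*>q_0^\pm\}$, a closed nowhere dense subset of
$\Gamma_0$. If $\mathcal N$ is empty, Theorem \ref{main} applies. In every case, a
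solution with the wave pattern of the planar problems exists in a space-time
neighborhood of each point of $\Gamma_0\setminus\mathcal N$.
\end{corollary}

\begin{remark}
We do not treat the points at which the strength of a shock tends to zero, such
as those of $\mathcal N$, nor data with $H_0\cdot N_0\neq0$. Uniqueness is
asserted among solutions of the free boundary problem, and not among all entropy
solutions.
\end{remark}

\section{Linear Stability I: Linearized Problem in the Wedge}

In this section we formulate the problem around the sheet on a fixed domain and
linearize it. We drop the index $\pm$ when we work on one side. A smooth function
is called \emph{flat} if it vanishes to infinite order at $t=0$.

\subsection*{Particle labels}
We use the classical integration of the frozen-in laws; see \cite{Ne}. Extend
$U_0^\pm$ smoothly across $\Gamma_0$, and let $U^{\circ,\pm}$ be the corresponding
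local smooth solutions of \eqref{sys}. Put $a_0(x)=(x_1-\psi_0(y),y)$, and define
$\mathsf R,\mathsf B$ by $\mathsf R(a_0)=\rho_0$ and
$\mathsf B(a_0)=(\nabla a_0)B_0$. To a map $a(t,x)\in\R\times\T^2$ with
$\det\nabla a>0$ we associate
\begin{equation}\label{lab}
\rho=\mathsf R(a)\det\nabla a,\qquad v=-(\nabla a)^{-1}\p_ta,\qquad
B=(\nabla a)^{-1}\mathsf B(a).
\end{equation}
These fields have three properties.

\smallskip
(K1) They satisfy the first and third equations of \eqref{sys}. By Piola's
identity, $\nabla\cdot H=(\det\nabla a)\,(\nabla\cdot(\mathsf R\mathsf B))(a)$,
which vanishes where $\pm a_1\ge0$. Both $D$ and $H\cdot\nabla$ are tangent to the
surface $\{a_1=0\}$.

(K2) The density, velocity, and field of $U^\circ$ are given by \eqref{lab} for
the solution $a^\circ$ of $Da^\circ=0$, $a^\circ|_{t=0}=a_0$.

(K3) Let $a$ and $a^\up$ be transported by $v$ and $v^\up$, and let them agree on
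a front which both flows cross in the same direction. Then \eqref{kin} holds.
Indeed, the tangential derivatives of $a-a^\up$ vanish on the front, and the two
transport equations give
\[
\nabla a=\nabla a^\up\Big(I-\frac{[v]\otimes N}{v_N-\sigma_t}\Big).
\]

\subsection*{The problem on a fixed domain}
A \emph{reference configuration} consists of functions $\hat a^\pm,\hat S^\pm$,
smooth near $\{0\}\times\Gamma_0$, and smooth fronts $\hat\psi,\hat\sigma^\pm$,
equal to $\psi_0$ at $t=0$, with the following properties. The states $\hat U^\pm$
defined by \eqref{lab} and $\hat S^\pm$ equal $U_*^\pm$ on $\{0\}\times\Gamma_0$.
We have $\p_1\hat a_1>0$, and $\hat a_1=0$ on $x_1=\hat\psi$. On a shock side,
$\hat\sigma_t|_{t=0}$ is the speed of the planar shock, and $\hat a=a^\circ$ on
$x_1=\hat\sigma$. On an expansion side, $\hat\sigma$ is an artificial front which
moves outward strictly faster than the fast waves of $U_*$. We set
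$(U^\up,a^\up)=(U^\circ,a^\circ)$ on a shock side, and
$(U^\up,a^\up)=(\hat U,\hat a)$ on an expansion side. A reference configuration
will be constructed in Section 5.

Let $Q_T=(0,T]\times[0,1]\times\T^2$, with variables $(t,s,y)$ and $T\le1$. The
unknown is
\[
u=\big(\tilde\psi(t,y),\ \tilde\sigma^\pm(t,y),\ \tilde a^\pm(t,s,y),\
\tilde S^\pm(t,s,y)\big),
\]
where $\tilde\sigma=0$ on an expansion side. Fix a cutoff $0\le\eta(s)\le1$,
supported near $s=0$, with $\eta(0)=1$. Put
$\hat\Phi=(1-s)\hat\psi+s\hat\sigma$ and
\begin{equation}\label{param}
\begin{gathered}
\psi=\hat\psi+t\tilde\psi,\qquad \sigma=\hat\sigma+t\tilde\sigma,\qquad
\Phi=\hat\Phi+t\eta\tilde\psi+ts\tilde\sigma,\qquad
S=\hat S|_{x_1=\hat\Phi}+\tilde S,\\
a=\hat a|_{x_1=\hat\Phi}+s\big(a^\up|_{x_1=\sigma}-a^\up|_{x_1=\hat\sigma}\big)
+t(1-s)(s\tilde a_1,\tilde a_2,\tilde a_3).
\end{gathered}
\end{equation}
Through $x_1=\Phi(t,s,y)$ we regard $a$ and $S$ as functions on the wedge between
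$\psi$ and $\sigma$. The symbols $\nabla$, $\p_1$, and $D$ keep their physical
meaning. Formula \eqref{param} parametrizes the nearby maps with $a_1=0$ on the
sheet $s=0$ and $a=a^\up$ on the outer front $s=1$. Hence, for \emph{every} small
$u$, the state $U$ given by \eqref{lab} satisfies the mass and induction
equations, $\nabla\cdot H=0$, the relations $v_N^\pm=\psi_t$ and $H_N^\pm=0$ on
the sheet, and \eqref{kin} on the outer fronts.

The remaining equations are collected in
\begin{equation}\label{P}
\cP(u)=\big(t\mathcal M(U^\pm),\ [q]|_{s=0},\ \mathcal B^\pm|_{s=1}\big),\qquad
\mathcal M(U)=(\rho Dv+\nabla q-H\cdot\nabla H,\ DS).
\end{equation}
On a shock side, $\mathcal B$ is the difference of the two sides of \eqref{dyn}.
On an expansion side, $\mathcal B=([v],[S])$. Since $|\Phi_s|/t$ is bounded above
and below, $\cP$ is a smooth function of $(t,s,y)$, up to $t=0$, and of the
derivatives of $u$ of order at most two with respect to $t\p_t$, $\p_s$, and
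$t\p_y$.

\subsection*{Linearization}
For a variation $\delta u$, introduce the good unknown of \cite{Al} and the
displacement:
\[
V=(\dot\rho,\dot v,\dot B,\dot S)=\delta U-\delta\Phi\,\p_1U,\qquad
\xi=\delta\Phi\,e_1-(\nabla a)^{-1}\delta a .
\]
Differentiation of \eqref{lab} gives
\begin{equation}\label{Vxi}
\dot\rho=-\nabla\cdot(\rho\xi),\qquad \dot v=D\xi-\xi\cdot\nabla v,\qquad
\dot B=B\cdot\nabla\xi-\xi\cdot\nabla B .
\end{equation}
Flat variations $\delta u$ correspond bijectively to flat quadruples
$(\xi,\dot S,\delta\psi,\delta\sigma)$ satisfying
\begin{equation}\label{xibc}
\xi^\pm\cdot N=\delta\psi\quad\text{on }s=0,\qquad
\xi=\delta\sigma\,\big(e_1-(\nabla a)^{-1}\p_1a^\up\big)\quad\text{on }s=1 .
\end{equation}
Let $\cL$ be the linearization of \eqref{sys} at $U$. Let
$\mathcal J(V,\delta\sigma)$ be the linearization of the eight relations
consisting of \eqref{kin} and $\mathcal B$. If $\cP'(u)\delta u=(f,h,g)$, then
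\begin{equation}\label{lin}
t\cL V=f-t\,\delta\Phi\,\p_1\mathcal M(U),\qquad
[\dot q]=h-[\p_1q]\,\delta\psi,\qquad \mathcal J(V,\delta\sigma)=(0,g).
\end{equation}
Here and in \eqref{dec} below, the interior source acts only in the momentum and
entropy equations.

\subsection*{The decoupled problem}
Define $\lambda^\pm$ on the sheet by the identity in \eqref{stab}, and extend it to
$Q_T$ by multiplication with $\eta(s)$. For small $T$ and $u$, the inequality in
\eqref{stab} holds throughout $Q_T$. Let $\cL_\lambda$ be obtained from $\cL$ by
adding $-\lambda\rho\,\nabla\cdot\dot H$ to the mass equation. Following
\cite{Tr05}, put
\[
\cE_\lambda(V)=\cE(V)-2\lambda\rho\,\dot v\cdot
\Big(\dot H-\frac{\dot p}{\rho c^2}H\Big).
\]
This form is positive definite by \eqref{stab} and the Cauchy--Schwarz
inequality. Freeze the coefficients, solve the principal part of $\cL_\lambda V$
for $\p_tV$, and pair it with $V$ by means of $\cE_\lambda$. The result is the
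divergence
\[
\tfrac12D\cE_\lambda+\nabla\cdot\big(\dot q(\dot v-\lambda\dot H)\big)
-H\cdot\nabla\big(\dot v\cdot\dot H-\tfrac\lambda2(\cE-\dot S^2)\big).
\]
Thus $\cE_\lambda$ symmetrizes $\cL_\lambda$, and the flux through the sheet is
$\dot q\,\dot w_N$, where $\dot w_N=(\dot v-\lambda\dot H)\cdot N$. As in
\cite[Section 3]{CW}, we consider a problem in which the perturbation of the sheet
does not appear:
\begin{equation}\label{dec}
\begin{cases}
t\cL_\lambda V=f&\text{in }Q_T,\\
[\dot q]=h_1,\quad[\dot w_N]=h_2&\text{on }s=0,\\
\mathcal J(V,\delta\sigma)=(0,g)&\text{on }s=1.
\end{cases}
\end{equation}
We then define $\xi$ by the second equation of \eqref{Vxi} and the second
condition of \eqref{xibc}, and we put $\varphi^\pm=\xi^\pm\cdot N|_{s=0}$.

\begin{lemma}\label{constraints}
If $V$, $\delta\sigma$, and $\xi$ are flat, then all of \eqref{Vxi} holds, and
$\nabla\cdot\dot H=0$. On the sheet,
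\begin{equation}\label{front}
\dot H_N^\pm=H^\pm\cdot\nabla\varphi^\pm-(\p_1H^\pm\cdot N)\varphi^\pm,\qquad
\dot w_N^\pm=Y\varphi^\pm+b^\pm\varphi^\pm,\qquad
Y[\varphi]=h_2-[b\varphi].
\end{equation}
Here $b=-(\p_1v-\lambda\p_1H)\cdot N$, and the tangential field
$Y=D^\pm-\lambda^\pm H^\pm\cdot\nabla$ is the same for the two signs.
\end{lemma}

\begin{proof}
Let $\dot\rho^\xi$ and $\dot B^\xi$ be defined by \eqref{Vxi}. Properties (K1) and
(K3) are identities in $a$. Hence $(\dot\rho^\xi,\dot v,\dot B^\xi)$ satisfies the
linearized mass and induction equations and the linearization of \eqref{kin}, and
its magnetic field is divergence-free. It follows that $\dot B-\dot B^\xi$ and
$\varrho=\dot\rho-\dot\rho^\xi$ vanish on $s=1$.

The first difference solves a homogeneous transport system along $D$. This field
is tangent to $s=0$ and incoming at $s=1$. The $L^2(ds\,dy)$ norm of the
difference therefore satisfies $t\frac{d}{dt}\|\cdot\|\le C\|\cdot\|$. Being flat,
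it vanishes. Now $\nabla\cdot\dot H=\nabla\cdot(\varrho B)$, and the modified mass
equation gives
\[
\p_t\varrho+\nabla\cdot(\varrho v)-\lambda\rho\,\nabla\cdot(\varrho B)=0 .
\]
This is a transport equation of the same kind, so $\varrho=0$.

By \eqref{Vxi}, $\dot v\cdot\nabla=[D,\xi\cdot\nabla]$ and
$\dot B\cdot\nabla=[B\cdot\nabla,\xi\cdot\nabla]$. Apply these commutators to
$x_1-\psi$. The functions $D(x_1-\psi)$ and $B\cdot\nabla(x_1-\psi)$ vanish on the
sheet, so their gradients are parallel to $N$ there. This gives the first two
identities in \eqref{front}. The third is the jump of the second.
\end{proof}

\section{Linear Stability II: Energy Estimates}

In this section we show that $\cP'(u)$ is invertible on flat functions, with a
tame estimate. Put
\[
Z_0=t\p_t,\quad Z_1=s(1-s)\p_s,\quad (Z_2,Z_3)=t\p_y,\qquad
\|w\|_{k,\gamma}^2=\sum_{|\alpha|+2j\le k}\int_{Q_T}
t^{-2\gamma}|Z^\alpha\p_s^jw|^2\,\frac{dt\,ds\,dy}{t^3}.
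\]
We call $|\alpha|+2j$ the \emph{weight} of the derivative, and we often omit
$\gamma$. For functions of $(t,y)$ the same norm is written $|h|_k$. Let
$|\cdot|_{1/2}$ be the interpolation norm halfway between $|\cdot|_0$ and
$|\cdot|_1$, and let $|h|_{k+1/2}=\sum_{|\alpha|\le k}|Z^\alpha h|_{1/2}$.

Cover $Q_T$, with bounded overlap, by \emph{boxes} in which $t\simeq t_0$ and
$|y-y_0|\lesssim t_0$. In the variables $\tau=\log(t/t_0)$, $s$, and
$y'=(y-y_0)/t_0$, a box has unit size. Our norms become there the usual
anisotropic norms with the weight $t_0^{-\gamma}e^{-\gamma\tau}$, uniformly in the
box.

\begin{lemma}\label{spaces}
{\rm(i)} We have $\sup|w|\le C\|w\|_{6,0}$. A function is flat if and only if all
its norms are finite.

{\rm(ii)} With constants independent of $\gamma\ge1$,
\begin{gather*}
\gamma\|w\|_k\le C\|w\|_{k+1},\qquad \gamma|h|_\nu\le C|h|_{\nu+1},\qquad
\big|w|_{s=0,1}\big|_{k-1}\le C\|w\|_k\quad(k\ge2),\\
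\big|w|_{s=0}\big|_{k-1/2}\le C\big(\|w\|_k+\|\eta\,\p_sw\|_{k-1}\big)\quad(k\ge1).
\end{gather*}
Given $m$, a flat $h$ has a flat extension $w$, supported near $s=0$, with
$\|w\|_{k+1}+\|\p_sw\|_k\le C|h|_{k+1/2}$ for all $k\le m$.

{\rm(iii)} Given $m_*$, there are operators $S_\theta$, $\theta\ge1$, independent
of $\gamma$, such that, for even indices and with constants depending on the
indices and on $\gamma$,
\[
\|S_\theta w\|_{m+j}\le C\theta^j\|w\|_m\quad(m,j\ge0),\qquad
\|w-S_\theta w\|_j\le C\theta^{j-m}\|w\|_m\quad(j\le m\le m_*).
\]
Consequently the norms of even index satisfy the usual interpolation inequalities.
\end{lemma}

\begin{proof}
The first two inequalities of (ii) follow by integrating
$t^{-2\gamma-3}Z_0|w|^2$; the term at $t=T$ has the favorable sign. Our norms are
therefore equivalent to the usual norms with large parameter $\gamma$. The other
assertions reduce, by a partition of unity, to standard facts in one box; cf.
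\cite{Al}. For (iii), near $s=0$ one takes the average of
\[
w\big(\tau-z_0/\theta,\ e^{z_1/\theta}s+z_4/\theta^2,\ y'+(z_2,z_3)/\theta\big)
\]
against a test function supported in $\{z_0,z_4>0\}$, with integral one and
vanishing moments of orders $1,\dots,m_*$. A field $Z_i$ moved onto the kernel
costs $\theta$, and $\p_s$ costs $\theta^2$. Taylor's formula gives the second
estimate. The end $s=1$ is treated by symmetry.
\end{proof}

We use two known results on linear symmetric hyperbolic systems with smooth
coefficients in a half-space.

\smallskip
(A) Suppose that the boundary matrix has constant rank on the boundary and that
the boundary condition is maximally dissipative. Then a smooth source vanishing
in the past gives a unique smooth solution vanishing in the past
\cite{Ra,Se}.

(B) Suppose that the boundary is noncharacteristic and that the boundary
condition has the form $\mathsf MW+\sum b_j\p_j\varsigma+b\varsigma=g$, with an
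unknown front $\varsigma$. Suppose that the principal coefficients stay close to
a compact set on which the two conclusions of Lemma \ref{shock}(i) hold. Then
smooth data vanishing in the past give a unique smooth solution vanishing in the
past. For large $\gamma$, in the norms with weight $e^{-\gamma\tau}$ on
$\{\tau\le\tau_1\}$,
\begin{equation}\label{L2}
\gamma\|W\|_0^2+|W|_0^2+|\varsigma|_1^2\le
C\big(\gamma^{-1}\|f\|_0^2+|g|_0^2\big),
\end{equation}
where $f$ is the interior source. The constants depend on finitely many
derivatives of the coefficients. This is Majda's theory \cite{Ma,Me01}, with the
symmetrizers of M\'etivier--Zumbrun \cite{MZ}.

\smallskip
Fix a large even integer $d_0\ge12$ and small numbers $T,\delta_0>0$. Let $u$ be
flat with $\|u\|_{d_0,0}\le\delta_0$. For an even $m\ge2$, define $\Lambda\ge1$ by
$\Lambda^{m+2}=1+\|u\|_{d_0+m+2,0}$. Every coefficient $\mathsf c$ below depends
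smoothly on $(t,s,y)$ and on a fixed finite number of derivatives of $u$, of
their traces, and of their averages in $s$. By interpolation and the chain rule,
if $d_0$ is large enough,
\begin{equation}\label{coef}
|Z^\alpha\p_s^j\mathsf c|\le C_m\Lambda^{(|\alpha|+2j-4)_+}
\qquad\text{for }|\alpha|+2j\le m+4 .
\end{equation}
Set
\[
\nn{W}=\sum_{k=1}^m\Lambda^{m-k}\|W\|_k,\qquad
\langle h\rangle_\nu=\sum_{k=1}^m\Lambda^{m-k}|h|_{k+\nu}
\quad(\nu=0,\pm\tfrac12,1).
\]
By \eqref{coef}, multiplication by a coefficient is bounded in these norms. More
generally, consider a product of a derivative of $\mathsf c$ and a derivative of
$W$, of total weight at most $k+2$, in which the second factor has weight at most
$k\le m$. Its $\|\cdot\|_0$ norm is at most $C\Lambda^{k-m}\nn W$. Until Theorem
\ref{tame}, all constants are independent of $u$, $\Lambda$, and $\gamma$. For
the data $F=(f,h_1,h_2,g)$ of \eqref{dec}, put
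\[
\nn F=\nn f+\langle h_1\rangle_{1/2}+\langle h_2\rangle_{1/2}+\langle g\rangle_0 .
\]

\begin{theorem}\label{decthm}
For flat $F$, problem \eqref{dec} has a unique flat solution, and so does the
transport problem for $\xi$. There is $\gamma_m$ such that, for
$\gamma\ge\gamma_m$,
\begin{equation}\label{decest}
\nn V+\langle\delta\sigma/t\rangle_0+\nn{\xi/t}
+\langle\varphi^\pm/t\rangle_{1/2}\le C_m\gamma^{-1/2}\nn F .
\end{equation}
\end{theorem}

\begin{proof}
The proof has five steps.

{\it Step 1. The $L^2$ estimate.} Extend $N$ by $(1,-\nabla_y\Phi)$, and use
$W^\pm=(\dot q,\dot w_N,\dot v_2,\dot v_3,\dot H,\dot S)^\pm$ as unknowns.
Subtract the extensions of $h_1,h_2$ given by Lemma \ref{spaces}(ii). This changes
the source by $O(\nn F)$ and the solution by $O(\gamma^{-1}\nn F)$, so we may assume
$h_1=h_2=0$. Symmetrize by $\cE_\lambda$, and multiply by $|\Phi_s|/t$. For
$W=(W^+,W^-)$ we obtain a symmetric system
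\[
LW=A_0Z_0W+A_1\p_sW+A_2Z_2W+A_3Z_3W+A_4W=f,\qquad A_0>0 .
\]
On $s=0$ the matrix $A_1$ is constant, with $A_1W\cdot W=2[\dot q\,\dot w_N]$. The
condition $[\dot q]=[\dot w_N]=0$ is maximally dissipative for it. Near $s=1$ the
matrix $A_1$ is invertible and $\lambda=0$. On a shock side, (B) applies in every
box with $\varsigma=\delta\sigma/t$, uniformly in the box, by Lemma
\ref{shock}(i). On an expansion side all characteristics enter at $s=1$, and the
boundary condition prescribes all of $W$.

Localize $W$ to the boxes and to neighborhoods of the two ends. Use (B) near a
shock and the energy identity elsewhere, and sum the squares. The cutoffs produce
errors $C\|W\|_0$ in the interior and $C|\varsigma|_0$ on the boundary. They are
absorbed for large $\gamma$. Thus \eqref{L2} holds on $Q_T$, with the boundary
norms taken on $s=1$.

{\it Step 2. Tangential derivatives.} There are coefficient matrices such that
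\begin{equation}\label{comm}
[L,Z_i]=\sum_l\mathsf c_{il}Z_l+\mathsf c_i+\mathsf c_i'L,\qquad
[L,\p_s]=\sum_l\mathsf c_l''Z_l+\mathsf c''\p_s+\mathsf c''' ;
\end{equation}
cf. \cite{Ra}. Indeed, $Z_iA_1$ vanishes on $s=0$, the operator $A_1\p_s$ equals
$L$ minus a tangential operator, and $A_1$ is invertible near $s=1$. Hence, for a
derivative $W'=Z^\alpha\p_s^jW$ of weight $k\le m$,
\begin{equation}\label{LW}
\Lambda^{m-k}\|LW'\|_0\le C(\nn f+\nn W)\qquad(k\ge1).
\end{equation}
Let $j=0$. If $Z^\alpha$ contains $Z_1$, then $W'$ vanishes at both ends.
Otherwise, $W'$ satisfies the homogeneous condition at $s=0$, and
$(W',Z^\alpha\varsigma)$ satisfies the condition at $s=1$ with data $Z^\alpha g$
plus commutators. These contain at most $k-1$ derivatives of $W$ and at most $k$
derivatives of $\varsigma$. By \eqref{coef} and Lemma \ref{spaces}(ii), they are
bounded by
$C\Lambda^{k-m}\gamma^{-1}(\langle W|_{s=1}\rangle_0+\langle\varsigma\rangle_1)$.
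We apply \eqref{L2} to $W'$.

{\it Step 3. Normal derivatives.} Let $j\ge1$. The energy identity gives
\[
\gamma\|W'\|_0^2\le C\Big(\|LW'\|_0^2+\sum_{s=0,1}|A_1W'|_0^2\Big),
\]
since $|A_1W'\cdot W'|\le C|A_1W'|^2$ at both ends. Apply $Z^\alpha\p_s^{j-1}$ to
the equation, after multiplying it by $A_1^{-1}$ if $s=1$. This expresses the
boundary value of $A_1W'$ by traces of derivatives of $f$ of weight at most
$k-2$, and by traces of $Z^\beta\p_s^iW$ with $i<j$ and $|\beta|\le|\alpha|+1$.
Here $|\beta|\le k-2i-1$ and $k-2i\ge2$. Lemma \ref{spaces}(ii) therefore bounds
$|A_1W'|_0$ by $C\Lambda^{k-m}(\nn f+\nn W)$. Adding the results of Steps 1--3 and
taking $\gamma$ large, we obtain
\[
\gamma\nn W^2+\langle W|_{s=1}\rangle_0^2+\langle\varsigma\rangle_1^2
\le C\big(\nn f^2+\langle g\rangle_0^2\big).
\]
This proves the bounds for $V$ and $\delta\sigma$ in \eqref{decest}.

{\it Step 4. Existence.} If the data vanish for small $t$, the problem is not
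singular. Split the source by a partition of unity in $s$, solve near each end by
(A) or (B), and cut off each solution near the opposite end. The error is supported
away from both ends. In each weighted Sobolev norm it is of relative size
$O(\gamma^{-1})$. A Neumann series gives a smooth solution. General flat data are
limits of such data in every norm, and the estimate gives convergence of the
solutions. The function $\xi/t$ solves a system with principal part $tD$, whose
boundary matrix vanishes at $s=0$ and is totally incoming at $s=1$. Steps 1--4
apply to it as well.

{\it Step 5. The sheet.} By Lemma \ref{constraints}, $\nabla\cdot\dot H=0$ and the
linearized mass equation holds without a source. Near $s=0$, the field $tD$ is a
combination of the $Z_i$. These two equations therefore express
$\p_s\dot H_N$ and $\p_s\dot v_N$ by $V$ and the $Z_iV$. Lemma \ref{spaces}(ii) gives
\begin{equation}\label{tr}
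\langle\dot H_N^\pm\rangle_{-1/2}+\langle\dot w_N^\pm\rangle_{-1/2}\le C\nn V .
\end{equation}
Put $\tilde\varphi^\pm=\varphi^\pm/t$ and
$X=\langle\tilde\varphi^+\rangle_{1/2}+\langle\tilde\varphi^-\rangle_{1/2}$. The
inverse of the transport operator $tY+1$ has norm $O(\gamma^{-1})$ for
$|\cdot|_0$ and $|\cdot|_1$, hence for $|\cdot|_{1/2}$. By commutation with
$Z^\alpha$, the same holds for $\langle\cdot\rangle_{1/2}$. The last identity in
\eqref{front} yields
\[
\langle[\tilde\varphi]\rangle_{1/2}\le C\gamma^{-1}\big(\langle h_2\rangle_{1/2}+X\big).
\]
Since $H^+\times H^-\neq0$, the fields $Z_0,Z_2,Z_3$ on the sheet are combinations
of $tY$ and $tH^\pm\cdot\nabla$. Apply these three fields to
$\tilde\varphi^-=\tilde\varphi^+-[\tilde\varphi]$, and use \eqref{front} and
\eqref{tr}. We find
\[
\langle\tilde\varphi^-\rangle_{1/2}\le
C\big(\nn V+\gamma^{-1}X+\langle[\tilde\varphi]\rangle_{1/2}\big).
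\]
For large $\gamma$ the last two inequalities give
$X\le C(\nn V+\gamma^{-1}\langle h_2\rangle_{1/2})$, which completes the proof.
\end{proof}

In \eqref{decest}, the fronts $\varphi^\pm$ have the same regularity as the
boundary data $h_1,h_2$. This allows us to restore the terms left out of
\eqref{dec}. We use $\|\cdot\|_{m,\gamma}$ also for vectors with interior and
boundary components. We increase the numbers $\gamma_m$ when necessary, and take
them nondecreasing in $m$.

\begin{theorem}\label{tame}
Let $d=d_0+4$. For flat $u$ with $\|u\|_{d_0,0}\le\delta_0$, the map $\cP'(u)$ is
bijective on flat functions. If $\cP'(u)\delta u=F$, then, for even $m\ge0$ and
$\gamma\ge\gamma_m$,
\begin{equation}\label{tameest}
\|\delta u\|_{m,\gamma}\le C_{m,\gamma}
\big(\|F\|_{m+d,\gamma}+\|u\|_{m+d,0}\|F\|_{0,\gamma}\big).
\end{equation}
Moreover, $\|\delta u\|_{m,\gamma}\le C(m,u)\|F\|_{m+d,\gamma}$, uniformly in
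$\gamma\ge\gamma_m$.
\end{theorem}

\begin{proof}
For data $F'$ of \eqref{dec}, take the solution given by Theorem \ref{decthm}, and
put
\[
\mathcal KF'=\big(-t(\eta\varphi^-+s\,\delta\sigma)\,\p_1\mathcal M(U),\
-[\p_1q]\varphi^-,\ [b\varphi],\ 0\big).
\]
The functions $t^2\p_1\mathcal M(U)$, $t\p_1q$, and $tb$ satisfy \eqref{coef}. By
\eqref{decest}, $\nn{\mathcal KF'}\le\frac12\nn{F'}$ for large $\gamma$. If
$F=(f,h,g)$, the series $F'=\sum_n\mathcal K^n(f,h,0,g)$ does not depend on $m$ or
$\gamma$ and converges in every norm. Its sum is flat and satisfies
$F'=(f,h,0,g)+\mathcal KF'$.

For the corresponding solution, \eqref{front} gives $Y[\varphi]=0$, so
$\varphi^+=\varphi^-=:\delta\psi$. By Lemma \ref{constraints},
$\cL_\lambda V=\cL V$, and \eqref{Vxi}--\eqref{lin} hold. Thus we have found
$\delta u$ with $\cP'(u)\delta u=F$. Conversely, any flat solution $\delta u$ gives
a solution of the same equation for $F'$, so it is unique.

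To recover $\delta\tilde a$ from $\xi$ we divide by $1-s$ or by $s(1-s)$, which
costs one normal derivative. We therefore use \eqref{decest} with $m+2$ in place of
$m$, and obtain
\[
\|\delta u\|_m\le C\sum_{k=1}^{m+2}\Lambda^{m+2-k}\|F\|_{k+1},\qquad
\Lambda^{m+4}=1+\|u\|_{m+d,0}.
\]
This is the last assertion of the theorem. Round each index $k+1$ up to an even
number and interpolate. The sum is at most
$C_{m,\gamma}(\|F\|_{m+4}+\Lambda^{m+4}\|F\|_0)$, which gives \eqref{tameest}.
\end{proof}

\section{Nonlinear Stability I: Rarefaction Waves and Approximate Solutions}

In this section we construct the exact centered waves, and then a reference
configuration whose error is flat. We start with a singular Cauchy problem.

\begin{lemma}\label{fuchs}
Let
\[
t\p_tw+\sum_j\mathcal C_j(t,z,w)\p_jw=\mathcal C_0(t,z,w)w+f
\]
be a symmetrizable hyperbolic system for $z\in\T^2$ or $z\in\R\times\T^2$. Suppose
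that, for small $w$, its coefficients and its uniformly positive symmetrizer are
bounded with all derivatives. Let $f$ be flat and compactly supported. Then there
is a unique solution with $\|w(t)\|_{H^m}=O(t^n)$ for all $m,n$, for a short time.
If the system is linear, the solution exists on the whole time interval.
\end{lemma}

\begin{proof}
Cut off $f$ near $t=0$, and solve with zero data. While $w$ is small in
$W^{1,\infty}$, the usual energy estimates give
$t\frac{d}{dt}\|w\|_{H^m}\le C_m(\|w\|_{H^m}+\|f\|_{H^m})$ for every $m$, in the norms
defined by the symmetrizer. Hence
\[
\|w(t)\|_{H^m}\le C_m\int_0^t(t/t')^{C_m}\|f(t')\|_{H^m}\frac{dt'}{t'}
\le C_{m,n}t^n .
\]
The case $m=3$ fixes a time of existence that is independent of the cutoff, and we
pass to the limit. The $L^2$ estimate for a difference gives uniqueness.
\end{proof}

We work on the $+$ side. Let $\ell,\mathsf r$ be left and right eigenvectors of
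$\cA(U,N)$ for $\mu$, with $\ell\mathsf r=1$ and
$\mathsf r\cdot\nabla_U\mu=1$. Put $\Pi=I-\mathsf r\ell$. The trace $\bar U(t,y)$
of a smooth solution on a fast characteristic $x_1=\chi$ satisfies
\begin{equation}\label{char}
\chi_t=\mu(\bar U,N),\qquad
\ell(\bar U,N)\Big(\p_t\bar U+\sum_{j=2,3}\cA_j(\bar U)\p_j\bar U\Big)=0 .
\end{equation}
In the variable $\zeta=(x_1-\chi)/t$, system \eqref{sys} reads
\begin{equation}\label{blow}
\mathsf E(U):=t\p_tU+\big(\cA(U,N)-\chi_t-\zeta\big)\p_\zeta U
+t\sum_{j=2,3}\cA_j(U)\p_jU=0 .
\end{equation}

\begin{lemma}\label{goursat}
Let $(\chi,\bar U)$ be smooth and satisfy \eqref{char}. All functions below are
smooth in $(t,\zeta,y)$ up to $t=0$.

{\rm(i)} Let $k\ge1$. Suppose that, on $\zeta=0$, $\mathsf E(U)=O(t^{k+1})$,
$U=\bar U+t^k\beta(y)\mathsf r+O(t^{k+1})$, and $\ell\,\p_\zeta U|_{t=0}\ge0$. Then
$\beta=0$.

{\rm(ii)} Suppose that $\mathsf E(U)$ and $U|_{\zeta=0}-\bar U$ are flat. After the
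addition of a flat function to $U$, and for a short time, $U=\bar U$ on $\zeta=0$
and $\mathsf E(U)$ vanishes to infinite order on $\zeta=0$. All derivatives of the
corrected function on $\zeta=0$ are uniquely determined.

{\rm(iii)} Suppose that $U=\bar U$ on $\zeta=0$ and that $U'-U$ is flat. Suppose
that $\mathsf E(U')=\mathsf E(U)$ for $0\le\zeta\le\zeta_0$, and that $U'=U$ on
$\zeta=\zeta_0$. Then $U'=U$ for $0\le\zeta\le\zeta_0$.
\end{lemma}

\begin{proof}
(i) Apply $\ell(U,N)$ to \eqref{blow} on $\zeta=0$, and subtract \eqref{char}. The
coefficient of $t^k$ is $(k+\ell\,\p_\zeta U|_{t=0})\beta$.

(ii) We determine the traces $U^{(j)}=\p_\zeta^jU|_{\zeta=0}$ successively,
starting from $U^{(0)}=\bar U$. The equation $\p_\zeta^j\mathsf E|_{\zeta=0}=0$
contains $U^{(j+1)}$ only in the term $(\cA-\mu)U^{(j+1)}$. Its $\Pi$-component
therefore determines $\Pi U^{(j+1)}$. Its $\ell$-component is \eqref{char} if
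$j=0$. If $j\ge1$, it is a scalar equation for $\beta_j=\ell U^{(j)}$ of the form
\[
t\Big(\p_t+\sum_{i=2,3}(\ell\cA_i\mathsf r)\p_i\Big)\beta_j=F_j(t,y,\beta_j).
\]
The function $F_j$ is quadratic in $\beta_j$ for $j=1$ and affine for $j\ge2$. The
traces of the given function solve these equations up to flat errors. Lemma
\ref{fuchs} gives unique flat corrections, on a time interval that is fixed at the
step $j=1$. Borel's lemma in $\zeta$, with values in the Fr\'echet space of flat
functions, realizes all the corrections by one flat function.

(iii) The difference solves a linear system with the principal coefficients of
$U$ and bounded terms of order zero. On $\zeta=0$ all eigenvalues of $\cA-\chi_t$
are nonpositive, so no energy enters there. Hence
$t\frac{d}{dt}\|U'-U\|_{L^2}\le C\|U'-U\|_{L^2}$, and flatness gives $U'=U$.
\end{proof}

\begin{proposition}\label{fan}
On an expansion side, let $\chi$ be the fast characteristic of $U^\circ$ issuing
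from $\Gamma_0$. There is a centered wave $U^c$ equal to $U^\circ$ on $x_1=\chi$,
and its Taylor series in $t$ is unique. It has a unique smooth fast characteristic
$\phi=\chi+t\zeta_1$ with $\zeta_1|_{t=0}=\zeta_*$, and $\phi\le\chi$. The wave
$U^c$ is represented as in \eqref{lab} by labels $a^c$, which are smooth in
$(t,\zeta,y)$ and equal $a^\circ$ on $x_1=\chi$.
\end{proposition}

\begin{proof}
{\it Step 1. The formal series.} Let $\bar U$ be the trace of $U^\circ$. Extend
$U_{(0)}$ a little beyond the interval $[\zeta_*,0]$, and seek
$U\sim\sum t^kU_{(k)}(\zeta,y)$. Since $\p_\zeta U_{(0)}=\mathsf r$, the equation of
order $k\ge1$ is
\[
kU_{(k)}+(\cA-\mu)\p_\zeta U_{(k)}+(U_{(k)}\cdot\nabla_U\cA)\,\mathsf r=f_k,
\]
with coefficients evaluated at $(U_{(0)},N_0)$ and with $f_k$ known. Write
$U_{(k)}=\beta\mathsf r+w$, where $\ell w=0$. The $\ell$-component is the algebraic
equation $(k+1)\beta+w\cdot\nabla_U\mu=\ell f_k$. The other components then form a
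regular linear differential system in $\zeta$ for $w$. We solve it with $w|_{\zeta=0}$
equal to the $\Pi$-component of the $k$th Taylor coefficient of $\bar U$. By Lemma
\ref{goursat}(i), the remaining component agrees as well.

{\it Step 2. The exact wave.} Borel's lemma and Lemma \ref{goursat}(ii) give a
smooth $U^a$, equal to $\bar U$ on $\zeta=0$, such that $\mathsf E(U^a)$ vanishes to
infinite order on both $t=0$ and $\zeta=0$. Let $f$ be
$\mathbf 1_{\{\zeta\le0\}}\mathsf E(U^a)$ times a cutoff equal to one near
$\{\zeta_*\le\zeta\le0\}$. Then $f$ is smooth and flat. Extend $U^a$ and the
coefficient $\zeta$ in \eqref{blow} to all $\zeta\in\R$, keeping them bounded with
all derivatives. Lemma \ref{fuchs} gives a flat $w$ with
$\mathsf E(U^a+w)-\mathsf E(U^a)=-f$. The proof of Lemma \ref{goursat}(iii), with
$\zeta_0=\infty$, shows that $w=0$ for $\zeta\ge0$. Thus $U^c=U^a+w$ is the required
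wave.

{\it Step 3. The trailing edge.} The surface $\chi+t\zeta_1$ is a fast
characteristic if and only if
\[
\p_t\zeta_1=t^{-1}\Big(\mu\big(U^c(t,\zeta_1,y),N-t(0,\nabla_y\zeta_1)\big)
-\chi_t-\zeta_1\Big).
\]
By \eqref{profile}, the right side is a smooth function of
$(t,y,\zeta_1,\nabla_y\zeta_1)$ up to $t=0$. This Hamilton--Jacobi equation has a
unique local smooth solution with data $\zeta_*$. Zero is also a solution. Hence
$\zeta_1$ satisfies a linear homogeneous transport equation, and $\zeta_1\le0$.

{\it Step 4. Labels.} In the variables $(t,\zeta,y)$, the field $tD$ is smooth,
tangent to $t=0$, and transversal to the surfaces $\zeta=\mathrm{const}$. So
$Da^c=0$, with $a^c=a^\circ$ on $\zeta=0$, has a smooth solution for small $t$. It
equals $(0,y)$ at $t=0$, so its physical gradient is smooth too. By (K3), formula
\eqref{lab} holds on $\zeta=0$. By (K1), it then holds along the particle paths.
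\end{proof}

\begin{proposition}\label{approx}
There is a reference configuration for which $\cP(0)$ is flat. On an expansion
side it can be chosen so that $\hat\sigma^\pm=\phi^\pm\pm t$, so that
$(\hat U,\hat a)=(U^c,a^c)$ on $x_1=\phi^\pm$, and so that $\mathcal M(\hat U)$
vanishes to infinite order on $x_1=\phi^\pm$.
\end{proposition}

\begin{proof}
{\it Step 1. Taylor series at the initial surface.} We seek $U^\pm$ as formal
series in $(t,x_1-\psi_0(y))$, and $\psi$ and the shock fronts as series in $t$. The
coefficients are to be smooth in $y$. We impose \eqref{sys}, the three conditions
$\psi_t=v_N^\pm$ and $[q]=0$, and \eqref{kin}--\eqref{dyn} on each shock. On each
trailing edge we impose $U=U^c$. The planar solutions give the leading terms.

At order $k\ge1$, the unknowns are the homogeneous parts of $U^\pm$ of degree $k$
and the coefficients of $t^{k+1}$ in the free fronts. For each $y$ they solve the
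linearized planar problem, with known polynomial right sides. On a trailing edge
it suffices to impose the seven $\Pi$-components. The eighth follows from Lemma
\ref{goursat}(i), because here $\p_\zeta U|_{t=0}=0$. The interior equations have
polynomial solutions, with eight free constants on each side. If there are $n$
shocks, we are left with $17+n$ linear equations for $17+n$ unknowns. It remains to
show that the homogeneous system has only the zero solution.

Let $z$ be the distance from the planar sheet, and let $\dot v_n$ be the velocity
component directed away from it. On either side,
\[
\dot q=\mathsf f\,(t-z/c_f)^k+\mathsf g\,(t+z/c_f)^k,\qquad
\rho c_f\dot v_n=\mathsf f\,(t-z/c_f)^k-\mathsf g\,(t+z/c_f)^k
\]
with real constants $\mathsf f,\mathsf g$. On an expansion side the boundary
condition gives $\mathsf g=0$. A shock lies at $z=Mc_ft$, and there
$\dot q\dot v_n\ge0$ by Lemma \ref{shock}(ii). Hence
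$|\mathsf g|\le\big(\frac{1-M}{1+M}\big)^k|\mathsf f|$. On the sheet, the values
$\dot q\dot v_n=(\mathsf f^2-\mathsf g^2)t^{2k}/(\rho c_f)$ from the two sides add
up to zero. So $\mathsf f=\mathsf g=0$ on both sides. The perturbation of $\psi$ then
vanishes, and those of the shocks vanish by Lemma \ref{shock}(ii). The remaining
six modes are multiples of $z^k$. They vanish on the outer fronts, hence
everywhere. The series therefore exist and are unique.

{\it Step 2. Labels.} Sum the series by Borel's lemma, and let $\hat\sigma$ be the
resulting front on a shock side. On an expansion side apply Lemma \ref{goursat}(ii)
at the trailing edge. The correction, cut off in $\zeta$, is smooth in $(t,x)$
because it is flat. Call the resulting states $U^a$.

The flow of $v^a$ is transversal to the shock, or to the trailing edge. Extend
everything smoothly to small negative $t$. Let $\hat a$ be transported by $v^a$,
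with $\hat a=a^\circ$ on the shock, or $\hat a=a^c$ on the edge. Put $\hat S=S^a$.
Then $\hat v=v^a$. By (K3), $(\hat\rho-\rho^a,\hat B-B^a)$ is flat on a shock and
zero on an edge. Along the particle paths it solves a linear system, whose source
vanishes to infinite order on $\{0\}\times\Gamma_0$ and on the edge. By
transversality, $\hat U-U^a$ vanishes to infinite order on the same sets.

On $\{0\}\times\Gamma_0$ we have $\hat a=(0,y)$, so
$\p_1\hat a_1=\det\nabla\hat a>0$ there. The surfaces $\{\hat a_1^\pm=0\}$ are swept out
by the particle paths from $\Gamma_0$. Their graphs therefore differ from the Borel
sum $\hat\psi$ by flat functions. Subtract from $\hat a_1^\pm$ its flat trace on
$x_1=\hat\psi$, multiplied by a cutoff function of $(x_1-\hat\psi)/t$ with small
support. This makes $\hat a^\pm_1=0$ on $x_1=\hat\psi$ and preserves all the other
properties.
\end{proof}

\section{Nonlinear Stability II: Iteration Scheme and Its Convergence}

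We fix the configuration of Proposition \ref{approx} and put
$\cQ(u)=\cP(u)-\cP(0)$. Since $\cP'(u)$ has an exact inverse, the simplest form of
the Nash--Moser method suffices; cf. \cite{SR}. We give the argument because the
admissible weights $\gamma$ depend on the order of differentiation.

\begin{proposition}\label{NM}
Let $m_*=24d$ and $\gamma_*=\gamma_{m_*}$. If $F$ is flat and
$\|F\|_{m_*+d,\gamma_*}$ is sufficiently small, there is a flat $u$ with
$\|u\|_{2d,0}\le\delta_0$ and $\cQ(u)=F$.
\end{proposition}

\begin{proof}
All indices are even. Let $u$ and $u+w$ lie in the ball
$\|\cdot\|_{2d,0}\le\delta_0$. The chain rule and interpolation in each box give
\begin{equation}\label{moser}
\begin{gathered}
\|\cQ(u)\|_{m,\gamma}\le C\|u\|_{m+d,\gamma},\qquad
\|\cQ'(u)w\|_{d,\gamma}\le C\|w\|_{2d,\gamma},\\
\|\cQ(u+w)-\cQ(u)-\cQ'(u)w\|_{d,\gamma}\le C\|w\|_{2d,0}\|w\|_{2d,\gamma}.
\end{gathered}
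\end{equation}
Starting from $u_0=0$ and a large $\theta_0$, define
\[
e_n=F-\cQ(u_n),\qquad w_n=\cQ'(u_n)^{-1}e_n,\qquad
u_{n+1}=u_n+S_{\theta_n}w_n,\qquad \theta_{n+1}=\theta_n^{3/2}.
\]
The scheme does not depend on $m$ or $\gamma$. For $m\ge m_*$ and
$\gamma\ge\gamma_m$, put
\[
\epsilon_n=\|e_n\|_{d,\gamma},\qquad
A_n=\|u_n\|_{m+2d,\gamma}+\|F\|_{m+d,\gamma}.
\]
Let $\epsilon_n^*,A_n^*$ be these numbers for $(m_*,\gamma_*)$. By \eqref{tameest},
\eqref{moser}, and Lemma \ref{spaces}(iii),
\begin{equation}\label{rec1}
\|w_n\|_{0,\gamma}\le C\epsilon_n,\quad
\|w_n\|_{m,\gamma}\le C\big(A_n+\|u_n\|_{m+d,0}\,\epsilon_n\big),\quad
A_{n+1}\le A_n+C\theta_n^{2d}\|w_n\|_{m,\gamma}.
\end{equation}
The error $e_{n+1}$ is $\cQ'(u_n)(I-S_{\theta_n})w_n$ minus the quadratic remainder.
Hence
\begin{equation}\label{rec2}
\epsilon_{n+1}\le C\theta_n^{-22d}\|w_n\|_{m_*,\gamma}
+C\theta_n^{4d}\epsilon_n^*\epsilon_n .
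\end{equation}
We claim that, with $K=K(m,\gamma)$,
\begin{equation}\label{claim}
\epsilon_n\le K\theta_n^{-10d},\qquad A_n\le K\theta_n^{6d}.
\end{equation}

{\it Step 1.} Take $(m,\gamma)=(m_*,\gamma_*)$ and $K=1$. If \eqref{claim} holds up
to $n$, then
$\|u_{n+1}\|_{2d,0}\le C\sum_i\theta_i^{-8d}\le\delta_0$ for large $\theta_0$.
Inequalities \eqref{rec1}--\eqref{rec2} give
\begin{equation}\label{next}
A_{n+1}\le CK\theta_n^{8d},\qquad \epsilon_{n+1}\le CK\theta_n^{-16d}.
\end{equation}
These imply \eqref{claim} for $n+1$ as soon as $\theta_n^d\ge C$. We fix $\theta_0$
accordingly, and then take $F$ so small that \eqref{claim} holds for $n=0$.

{\it Step 2.} Take $m=m_*$ and any $\gamma\ge\gamma_*$. By Step 1,
$\|u_n\|_{m_*+d,0}\le\theta_n^{6d}$ and $\epsilon_n^*\le\theta_n^{-10d}$. So
\eqref{claim} again implies \eqref{next}, with a new $C$ independent of $K$. We start
the induction at an index with $\theta_n^d\ge C$, and choose $K$ to cover that
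index and the earlier ones.

{\it Step 3.} For general $(m,\gamma)$, the numbers $\epsilon_n$ are bounded by Step
2. Thus $A_{n+1}\le C\theta_n^{2d}A_n$, and \eqref{claim} follows in the same way.

By interpolation, $\|u_{n+1}-u_n\|_{m/2,\gamma}\le C\theta_n^{-2d}$ for all large $m$
divisible by $4$ and all large $\gamma$. Hence $u_n$ converges in every norm to a
flat function $u$, and $\cQ(u)=F$.
\end{proof}

\section{Nonlinear Stability III: Existence and Uniqueness of the Riemann
Configuration}

We now prove the results of Section 2.

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1. Existence.} Choose the support of $\eta$ so small that it does not
meet the trailing edges. Then, on an expansion side, $\Phi=\hat\Phi$ near and beyond
the edge. Let $F^*$ equal the interior component of $\cP(0)$ between a trailing edge
and its artificial front, and let it be zero elsewhere. Its boundary components are
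zero. By Proposition \ref{approx}, $F^*$ is smooth and flat. Let $\kappa(t)$ be a
cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. The function
$\kappa(t/T_1)(F^*-\cP(0))$ tends to zero in every norm as $T_1\to0$. Proposition
\ref{NM} therefore gives a flat $u$ with $\cP(u)=F^*$ for small $t$.

The resulting states and fronts differ from the reference configuration by flat
functions. So they are smooth in $(t,x)$ on the closed wedges. They satisfy
\eqref{sheet}, and \eqref{kin}--\eqref{dyn} on the shocks. They solve \eqref{sys}
between the sheet and the shocks or trailing edges.

Between a trailing edge and its artificial front, $U$ and $\hat U$ solve \eqref{sys}
with the same source. They agree on the artificial front, by $\mathcal B=0$ and
\eqref{kin}. Lemma \ref{goursat}(iii) gives $U=\hat U$ in this region. In
particular, $U=U^c$ on the edge. We discard this region and put $U^c$ between $\phi$
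and $\chi$. Beyond the leading edges and the shocks we put $U^\circ$.

By (K1), $\nabla\cdot H=0$ in every region, and $H_N$ is continuous across every
front. Hence $U$ is a weak solution of \eqref{mhd}. Lax's inequalities and the
increase of entropy across the shocks hold at $t=0$, and persist for a short time.
This solves the free boundary problem.

{\it Step 2. Uniqueness outside the wedge.} Let $\check U$ be another solution. No
characteristic enters the outer regions through $\check\chi^\pm$, so
$\check U=U^\circ$ there. On an expansion side it follows that $\check\chi=\chi$. By
Proposition \ref{fan}, the two centered waves differ by a flat function. The
argument of Lemma \ref{goursat}(iii), applied between $\check\phi$ and $\chi$, shows
that they agree there. Hence $\check\phi=\phi$.

{\it Step 3. Uniqueness in the wedge.} By Step 1 of the proof of Proposition
\ref{approx}, the states and fronts of $\check U$ in the wedge have the same Taylor
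series as the reference configuration. On a trailing edge, $\check U-\hat U$ vanishes
to infinite order, by Lemma \ref{goursat}(ii). We extend $\check U$ by $\hat U$ up to
the artificial front. Let $\check a$ be the labels transported by $\check v$ from the
outer fronts, where they equal $a^\up$. Every particle path in the open wedge comes
from an outer front. As in Proposition \ref{approx}, $\check a-\hat a$ is flat,
$\check a_1=0$ on the sheet, and \eqref{lab} holds. Thus $\check U$ corresponds to a
flat $\check u$ with $\cP(\check u)=F^*$ for small $t$.

Put $w=\check u-u$. Then $\cP'(u)w$ is a quadratic form, with smooth bounded
coefficients, in the derivatives of $w$ of weight at most four and their traces. Fix
an even $m\ge d+10$. In each product that occurs in the norm
$\|\cP'(u)w\|_{m+d}$, one factor has weight at most $m$. The other is uniformly
small for small $t$, because $w$ is flat. With $w_1=\kappa(t/T_1)w$, the last
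assertion of Theorem \ref{tame} gives, for small $T_1$,
\[
\|w_1\|_{m,\gamma}\le C\|\cP'(u)w_1\|_{m+d,\gamma}
\le\tfrac12\|w_1\|_{m,\gamma}+C(T_1)\,T_1^{-\gamma},
\]
uniformly for large $\gamma$. Letting $\gamma\to\infty$, we find $w=0$ for $t<T_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Here $U_*^\pm=U_0^\pm$ on $\Gamma_0$, so both sides are expansion sides with
$\zeta_*=0$. In Proposition \ref{fan} we get $\zeta_1=0$, that is,
$\phi^\pm=\chi^\pm$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The two wave curves in the $(q,v_n)$-plane are of class $C^2$ and transversal at the
planar sheet. By the implicit function theorem, $U_*^\pm$ is continuous and close to
$\bar U^\pm$. It is smooth off $\mathcal N$, since locally one uses a single smooth
branch of each curve. Condition \eqref{stab} is open, and weak shocks are stable by
Lemma \ref{shock}(iii). If $\mathcal N$ is empty, (H1)--(H3) follow.

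Let $y_0\notin\mathcal N$. Choose small smooth functions $\varsigma^\pm$ on $\T^2$,
equal to $q_*-q_0^\pm$ near $y_0$, each of which is everywhere positive or everywhere
nonpositive. Keeping $H_0^+$ fixed, change the trace of $\rho_0^+$ so that
$q_0^++\varsigma^+=q_0^-+\varsigma^-$. Then change the trace of $v_0^+\cdot N_0$ so
that the two fast waves with pressure increments $\varsigma^\pm$ lead to the same
normal velocity. These changes are small and smooth, and vanish near $y_0$. Extend them
off $\Gamma_0$ by a cutoff, and apply Theorem \ref{main} to the new data.
\end{proof}

\section{Stability of Fast Shocks: Proof of Lemma \ref{shock}}

We use the frame \eqref{frame}, in which $c^2+c_A^2=1$. The boundary matrix
corresponds to the quadratic form
\[
\mathcal F(V)=M\cE(V)+2\dot q\,\dot v_1 ,
\]
which has exactly one negative direction. We consider waves
$e^{i(k\cdot x-\omega t)}$, so that $\Omega=\omega-Mk_1$. Put
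\[
z=-\frac{k_1}{\Omega},\qquad \varkappa=\frac{k_2^2}{\Omega^2},\qquad
\varepsilon=c_A^2c^2\varkappa,\qquad
P=\frac{1-\varepsilon}{1-c_A^2\varkappa}=c^2+\frac{c_A^2}{1-c_A^2\varkappa}.
\]
Relation \eqref{disp} takes either of the forms
\begin{equation}\label{disp2}
z^2=\frac1{1-\varepsilon}-\frac{k_2^2+k_3^2}{\Omega^2},\qquad
P(k_1^2+k_3^2)+c^2k_2^2=\Omega^2 ,
\end{equation}
and on its solutions
\begin{equation}\label{Delta2}
\Delta=\frac{1-M^2}{(r-1)M^2}-G(1-Mz)-(1-z^2P)-\frac{\varepsilon}{rM^2}.
\end{equation}
The proof is divided into five steps.

\smallskip
{\it Step 1. Multiple roots.} The characteristic roots are $\Omega=0$ (twice),
$\Omega=\pm c_Ak_2$, and the roots of \eqref{disp}. For real $k\neq0$, a multiple root
has either $\Omega=0$, or $k_1=k_3=0$ and $\Omega=\pm c_Ak_2$.

If $\Omega=0$, then on the kernel $\dot v_1=0$ when $k_2\ne0$, and $\dot q=0$ when
$k_2=0$. In the other case $\dot H_2=0$ on the kernel. Then $\dot q=0$ unless $c_A=c$.
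If $c_A=c$, we have $|\dot v_2|=|\dot q|/c$ and $|\dot H_1|=|\dot v_1|$, so that
$2|\dot q\dot v_1|\le\frac c2\cE$, where $c^2/4=\frac18<M^2$. In all cases $\mathcal F$
is positive definite on the kernel. This proves the second assertion of (i).

\smallskip
{\it Step 2. The linearized jump conditions.} Let the front be $x_1=\sigma(t,y)$, and
put $\delta=(r-1)/r$ and $g=G(r-1)M^2$. Linearization of \eqref{kin}--\eqref{dyn},
with $U^\up$ fixed, gives
\begin{equation}\label{RH}
\begin{gathered}
M\dot\rho+\dot v_1=\delta\sigma_t,\qquad M\dot v_1+\dot q=-M\delta\sigma_t,\qquad
M(\dot p-c^2\dot\rho)=-g\delta\sigma_t,\\
M\dot v_2=\delta\Big(rM^2-\frac{c_A^2}{r}\Big)\p_2\sigma,\qquad
M\dot v_3=\delta rM^2\p_3\sigma,\qquad \dot H=c_A(\delta\,\p_2\sigma,\dot\rho,0).
\end{gathered}
\end{equation}
In this section $\delta$ is a number and not a variation. The third relation is the
classical identity $e_S\,dS=\frac12[1/\rho]^2\,d(j^2)$ along the Hugoniot curve. Since
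$\dot q=\dot p+c_A^2\dot\rho$, we obtain
\[
(1-M^2)\dot v_1=(1+M^2-g)\,\delta\sigma_t,\qquad
(1-M^2)\dot q=-M(2-g)\,\delta\sigma_t .
\]
The condition $\Delta>0$ at $k_2=0$, $z=M$ reads $(G+1)(r-1)M^2<1$. Hence $g<1$, and
$\dot q\dot v_1<0$ when $\sigma_t\ne0$. The shock advances in the direction $-e_1$, so
this proves (ii).

\smallskip
{\it Step 3. The Lopatinskii determinant.} For $\operatorname{Im}\omega>0$ and real
$(k_2,k_3)$, exactly one mode grows as $x_1\to+\infty$. For this mode
$\operatorname{Im}k_1<0$, so that
$\operatorname{Im}\Omega>M|\operatorname{Im}k_1|$. It is therefore magnetosonic, and its
amplitude $V'$ is
\[
\rho'=1,\quad S'=0,\quad q'=1-\varepsilon,\quad
v'=\Omega^{-1}(Pk_1,c^2k_2,Pk_3),\quad H'=c_A\big(e_2-\Omega^{-1}k_2v'\big).
\]
The stable subspace is $\{V:\mathcal F(V,V')=0\}$, where $\mathcal F(\cdot,\cdot)$ is the
bilinear form. For $V$ given by \eqref{RH},
\[
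\frac{\mathcal F(V,V')}{i\delta\sigma}
=-\omega\Big(1-\varepsilon-g-\frac{MPk_1}{\Omega}\Big)
+\Big(rM^2-\frac{c_A^2}r\Big)\frac{c^2k_2^2}{\Omega}
+\frac{rM^2Pk_3^2}{\Omega}-Mc_A^2\varkappa Pk_1 .
\]
Insert $\omega=\Omega+Mk_1$, and use \eqref{disp2} and \eqref{Delta2}. The right side
equals $-(r-1)M^2\Omega\Delta$.

The energy identity for the growing mode gives
\begin{equation}\label{flux}
-2\operatorname{Re}(q'\bar v_1')
=\frac{\operatorname{Im}\Omega}{|\operatorname{Im}k_1|}\,\cE(V')\ge M\cE(V'),
\end{equation}
where $\cE$ is now the Hermitian form. Normalize $|\omega|^2+k_2^2+k_3^2=1$, and consider
any limit of such modes. If the limit of $\Omega$ is real, so is that of $k_1$. By
\eqref{flux} and Step 1, the limit is then a simple root, and its group velocity
satisfies $\p_{k_1}\Omega\le-M$. In particular $\Omega\ne0$ and
$\Omega^2\ne c_A^2k_2^2$, since either equality together with \eqref{disp} gives a
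multiple root. Thus $V'$ stays bounded and $\Omega$ stays away from zero. It remains to
show that $\Delta\ne0$ for all these modes and their limits.

\smallskip
{\it Step 4. Absence of zeros.} We have
$\cE(V')\ge(1+c_A^2|\varkappa|)|v_1'|^2+c^2(1+c^2|\varkappa|)$. By \eqref{flux},
\[
|1-\varepsilon|^2\ge M^2c^2(1+c_A^2|\varkappa|)(1+c^2|\varkappa|)
\ge4M^2\frac{c}{c_A}|\varepsilon| .
\]
Suppose that $|1-\varepsilon|\le c_Ac$. Since $c_Ac\le\frac12$, we get
$|\varepsilon|\ge\frac12$, and then
$M^2\le\frac12c_A^3c\le\frac{3\sqrt3}{32}<\frac16$. This is excluded, so
$|1-\varepsilon|>c_Ac$.

If $k_2=k_3=0$, then $z=1$, and $\Delta$ takes the value $\Delta_0$ that it has for the
real wave at normal incidence. By assumption $\Delta_0>0$. Otherwise, by \eqref{disp2},
\[
\operatorname{Im}z^2=\frac{\operatorname{Im}\Omega^2}{|\Omega|^4}
\Big(k_2^2+k_3^2-\frac{c_A^2c^2k_2^2}{|1-\varepsilon|^2}\Big)
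\]
has the sign of $\operatorname{Im}\Omega^2$, and $z^2\ge1$ if $\Omega^2<0$. Hence
$z^2\notin(-\infty,0]$ for $\operatorname{Im}\omega>0$. By connectedness,
$\operatorname{Re}z>0$. So $\operatorname{Im}z$ has the sign of $\operatorname{Im}\Omega^2$,
and in the limits it has this sign or vanishes. There are three cases.

If $\Omega^2$ is not real, the imaginary part of each term in \eqref{Delta} is zero or
has the sign of $\operatorname{Im}\Omega^2$. That of the third term is not zero. If
$\Omega^2<0$, then $z\ge1$, and \eqref{Delta} gives $\Delta\ge\Delta_0>0$. If $\Omega$ is
real, then $\Delta>0$ by Step 3 and the definition of a stable shock. This completes the
proof of (i).

\smallskip
{\it Step 5. The sufficient condition.} For a real simple root with $\Omega\ne0$,
relation \eqref{disp} gives $0\le\varepsilon<1$ and
\[
-\p_{k_1}\Omega=\frac{z(1-\varepsilon)^2}{1-2\varepsilon}.
\]
Since $\varkappa\ge4\varepsilon$, we have
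$z^2\le(1-2\varepsilon)^2/(1-\varepsilon)$ by \eqref{disp2}. Thus
$\p_{k_1}\Omega\le-M$ implies $M^2\le(1-\varepsilon)^3$, that is,
$\varepsilon\le1-M^{2/3}<\frac12$. The wave is therefore a fast wave, so that
$c_A^2\varkappa<1$ and $P\ge1$. Moreover,
\[
z\ge M\frac{1-2\varepsilon}{(1-\varepsilon)^2}\ge z_0>0 .
\]
Now \eqref{Delta2} shows that \eqref{suff} implies $\Delta>0$. As $r\to1$ we have
$M\to1$, and the right side of \eqref{suff} tends to zero. The left side tends to
$c_f^{-1}\p_\rho(\rho c_f)>0$, the derivative being taken at fixed $S$ and $B$. This
proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes
quasi-lin\'eaires hyperboliques multidimensionnels, {\it Comm. Partial Differential
Equations} 14 (1989), 173--230.

\bibitem{CW} G.-Q. Chen and Y.-G. Wang, Existence and stability of compressible
current-vortex sheets in three-dimensional magnetohydrodynamics, {\it Arch. Ration.
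Mech. Anal.} 187 (2008), 369--408; arXiv:math/0610251.

\bibitem{CL} S. Chen and D. Li, Cauchy problem with general discontinuous initial data
along a smooth curve for 2-d Euler system, {\it J. Differential Equations} 257 (2014),
1939--1988.

\bibitem{CS} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two
space dimensions, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 85--139.

\bibitem{GK} C. S. Gardner and M. D. Kruskal, Stability of plane magnetohydrodynamic
shocks, {\it Phys. Fluids} 7 (1964), 700--706.

\bibitem{Ha} E. Harabetian, A convergent series expansion for hyperbolic systems of
conservation laws, {\it Trans. Amer. Math. Soc.} 294 (1986), 383--424.

\bibitem{JL} J. Jia and T. Luo, Multi-dimensional structural stability of mixed Riemann
configurations containing centered rarefaction waves and surfaces of discontinuities of
gas dynamics, arXiv:2603.14696.

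\bibitem{Li} D. Li, Rarefaction and shock waves for multidimensional hyperbolic
conservation laws, {\it Comm. Partial Differential Equations} 16 (1991), 425--450.

\bibitem{LY} T.-T. Li and W.-C. Yu, {\it Boundary Value Problems for Quasilinear
Hyperbolic Systems}, Duke University Mathematics Series V, 1985.

\bibitem{LuY} T.-W. Luo and P. Yu, On the stability of multi-dimensional rarefaction
waves I, II, {\it Ann. of Math.} 202 (2025).

\bibitem{Ma} A. Majda, The stability of multidimensional shock fronts; The existence of
multidimensional shock fronts, {\it Mem. Amer. Math. Soc.}, nos. 275 and 281 (1983).

\bibitem{Me86} G. M\'etivier, Interaction de deux chocs pour un syst\`eme de deux lois de
conservation, en dimension deux d'espace, {\it Trans. Amer. Math. Soc.} 296 (1986),
431--479.

\bibitem{Me91} G. M\'etivier, Ondes soniques, {\it J. Math. Pures Appl.} 70 (1991),
197--268.

\bibitem{Me01} G. M\'etivier, Stability of multidimensional shocks, in {\it Advances in
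the Theory of Shock Waves}, Birkh\"auser, 2001, 25--103.

\bibitem{MZ} G. M\'etivier and K. Zumbrun, Hyperbolic boundary value problems for
symmetric systems with variable multiplicities, {\it J. Differential Equations} 211
(2005), 61--134.

\bibitem{Ne} W. A. Newcomb, Lagrangian and Hamiltonian methods in magnetohydrodynamics,
{\it Nucl. Fusion Suppl.} Part 2 (1962), 451--463.

\bibitem{Ra} J. Rauch, Symmetric positive systems with boundary characteristic of
constant multiplicity, {\it Trans. Amer. Math. Soc.} 291 (1985), 167--187.

\bibitem{Re} A. D. Rendall, Reduction of the characteristic initial value problem to the
Cauchy problem and its applications to the Einstein equations, {\it Proc. Roy. Soc.
London A} 427 (1990), 221--239.

\bibitem{SR} X. Saint Raymond, A simple Nash--Moser implicit function theorem,
{\it Enseign. Math.} 35 (1989), 217--226.

\bibitem{Se} P. Secchi, The initial boundary value problem for linear symmetric
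hyperbolic systems with characteristic boundary of constant multiplicity,
{\it Differential Integral Equations} 9 (1996), 671--700.

\bibitem{Tr03} Y. Trakhinin, A complete 2D stability analysis of fast MHD shocks in an
ideal gas, {\it Comm. Math. Phys.} 236 (2003), 65--92.

\bibitem{Tr05} Y. Trakhinin, Existence of compressible current-vortex sheets: variable
coefficients linear analysis, {\it Arch. Ration. Mech. Anal.} 177 (2005), 331--366.

\bibitem{Tr09} Y. Trakhinin, The existence of current-vortex sheets in ideal
compressible magnetohydrodynamics, {\it Arch. Ration. Mech. Anal.} 191 (2009), 245--310.

\bibitem{Zh} J. Zhang, On the incompressible limit of current-vortex sheets with or
without surface tension, arXiv:2405.00421.

\end{thebibliography}
\end{document}
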